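\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\K{\mathbb K}
\def\T{\mathcal T}
\def\Q{\mathcal Q}
\def\eps{\varepsilon}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\dv{\operatorname{div}}

\begin{document}
\title[Trilinear integrals in arbitrary dimensions]{Implicitly oscillatory trilinear integrals in arbitrary dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Formulation of the main results}
Fix a connected open set $B\subset\R^d$ and real analytic submersions $\varphi_j:B\to\R^{d_j}$, $j=1,2,3$. The dimensions $d$ and $d_j\ge1$ are arbitrary. For $\eta\in C_0^\infty(B)$ set
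\[
\T(f_1,f_2,f_3)=\int\prod_{j=1}^3(f_j\circ\varphi_j)\,\eta\,dx .
\]
A \emph{resonance} in a nonempty connected open set $\Omega\subset B$ is a triple of real analytic functions $F_j:\varphi_j(\Omega)\to\R$ with $\sum_jF_j\circ\varphi_j\equiv0$ in $\Omega$. It is \emph{trivial} if each $F_j$ is constant. Two of the mappings have a \emph{common factor} if some nontrivial resonance involves only those two.

Christ \cite[\S1.2]{C1} asked when an integral of a product of functions composed with analytic submersions is controlled by Sobolev norms of negative order. We answer this question for three factors.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item Every resonance is trivial.
\item For every $\eta\in C_0^\infty(B)$ and $p\in(3,\infty)$ there exist $\sigma<0$ and $C<\infty$ such that
\[
|\T(f_1,f_2,f_3)|\le C\prod_{j=1}^3\|f_j\|_{W^{p,\sigma}}\qquad\text{for all }f_j\in L^p(\R^{d_j}).
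\]
\end{enumerate}
\end{theorem}

For configurations such as corners, some pairs do have common factors, and smoothing can occur only in certain directions. The following setting includes these.

\begin{hypothesis}\label{hyp}
The mappings $\varphi_1,\varphi_2$ have no common factor. For $j=1,2$ we have $\varphi_j=(\varphi_j',\varphi_j'')\in\R^{n_j}\times\R^{d_j-n_j}$ with $n_j\ge1$, where $\varphi_j''$ is locally a function of $\varphi_3$. Every analytic function that is locally a function of $\varphi_j$, and also of $\varphi_3$, is locally a function of $\varphi_j''$.
\end{hypothesis}

Write $y=(y',y'')$ for points of $\R^{d_j}$ and $(\xi',\xi'')$ for the dual variables. If no pair has a common factor, then the hypothesis holds with $n_j=d_j$.

\begin{theorem}\label{directional}
Assume Hypothesis~\ref{hyp}, and assume that in every resonance $F_1$ and $F_2$ are locally independent of $y'$. For each $\eta$ there exist $\delta>0$ and $C<\infty$ such that for all $\lambda\ge1$,
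\[
|\T(f_1,f_2,f_3)|\le C\lambda^{-\delta}\prod_j\|f_j\|_\infty
\]
whenever $\widehat{f_1},\widehat{f_2}$ are supported where $|\xi'|\le\lambda$ and one of them is supported where $|\xi'|\ge\lambda/4$.
\end{theorem}

Both theorems follow from an inverse theorem, in which resonances are permitted.

\begin{theorem}\label{inverse}
Assume Hypothesis~\ref{hyp}. For each $\eta$ and $\eps>0$ there exist $\delta>0$ and $\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$ and $\|f_j\|_\infty\le1$. Let $\widehat{f_1},\widehat{f_2}$ be supported where $|\xi'|\le\lambda$, and suppose that $|\T(f_1,f_2,f_3)|\ge\lambda^{-\delta}$. Then there exist a resonance $(F_j)$ in a ball $B'$, a function $\psi\in C^1_0(B')$ with $\|\psi\|_{C^1}\le1$, and functions $a_1,a_2$ bounded by $1$, such that
\begin{equation}\label{corr}
\Big|\int\psi\,(a_1\circ\varphi_1'')(a_2\circ\varphi_2'')\,\big((e^{-iF_3}f_3)\circ\varphi_3\big)\,dx\Big|\ge\lambda^{-\eps}.
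\end{equation}
\end{theorem}

For two factors, smoothing is governed by H\"ormander's condition, as in the theory of Christ, Nagel, Stein, and Wainger \cite{CNSW}. For three mappings from $\R^2$ to $\R^1$, Bourgain \cite{Bo} treated one example, Joly, M\'etivier, and Rauch \cite{JMR} proved weak continuity, and Christ \cite{C1} and Christ and Zhou \cite{CZ} proved the Sobolev inequality. Christ \cite{C2} reached four planar mappings under three auxiliary hypotheses. We deduce his theorem, without those hypotheses, in \S\ref{sec:cons}.

For mappings of higher rank, the published inequalities known to us concern special translation invariant configurations. Christ, Durcik, and Roos \cite{CDR} treated the corner $(x_1+t,x_2)$, $(x_1,x_2+t^2)$, $(x_1,x_2)$. Hsu and Lin \cite{HL} characterized the analytic curves that can replace $(t,t^2)$. Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} treated any number of factors $f_j(x+P_j(t)e_j)$ with polynomials of distinct degrees; see also \cite{DFR}. The theorems above require no group invariance, transversality, or curvature assumption.

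\subsection{Hypotheses, and comments on them}
The conditions on resonances are necessary, for the reason given in \cite{C2}. If $(F_j)$ is a resonance and $f_j=\chi_je^{i\tau F_j}$ with suitable cutoffs $\chi_j$, then $\T$ is a nonzero constant. On the other hand, $f_j$ has frequency comparable to $\tau$ wherever $\nabla F_j\ne0$, so its negative Sobolev norms tend to zero. This proves (2)$\Rightarrow$(1) in Theorem~\ref{main}. The same example, with $\nabla_{y'}$ in place of $\nabla$, applies to Theorem~\ref{directional}.

By Frobenius' theorem, the splitting in Hypothesis~\ref{hyp} exists in suitable coordinates near a generic point, unless $\varphi_j$ is a function of $\varphi_3$. The corner of \cite{CDR} satisfies the hypotheses of Theorem~\ref{directional}, with $\varphi_1''=x_2$ and $\varphi_2''=x_1$. Indeed, the $t$ derivative of a resonance is an identity $g(x_1+t,x_2)=t\,h(x_1,x_2+t^2)$. If $g\ne0$, apply $\partial_t-2t\partial_{x_2}$ to its logarithm. With $(x_1+t,x_2)$ held fixed, this expresses $1/t$ as an affine function of $t$, which is impossible.

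We do not compute the exponents. We do not treat triples in which every pair has a common factor, nor general systems of four or more mappings.

\medskip
As in \cite{C1,CDR,C2}, the Cauchy-Schwarz inequality removes one factor and leads to an approximate linear equation for local frequencies. Two further difficulties arise in higher rank.

First, the unknowns are vectors, and the equation may have wild solutions. For example, impose $\langle\xi(y)-\xi(\tilde y),y-\tilde y\rangle=0$ whenever $y-\tilde y$ is null for the Lorentz form $\langle\cdot,\cdot\rangle$. Any derivation of the field $\R$, applied to the coordinates of $y$, gives a solution. Approximate solutions of this kind are excluded in \S\S\ref{sec:add}--\ref{sec:eq}. There we use the ratio set device of sum-product theory \cite{BKT} and Hyers' stability argument \cite{Hy}.

Second, a field of local frequencies need not be a gradient, so it cannot be removed by modulation. In \S\ref{sec:freq} we regard it as a connection, and lower the covariant frequency step by step until the connection is nearly flat. This uses nilpotent approximation \cite{RS}, and the replacement of a function by a dual function, which we learned from Peluse and Prendiville \cite{PP}.

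\section{Parameters and conventions}\label{sec:conv}

We argue by contradiction, along a sequence $\lambda\to\infty$, and pass to subsequences freely. The mappings $\varphi_j$ and the meromorphic functions formed from them are fixed. Everything else may depend on $\lambda$.

Write $a\la b$, or $a=O^*(b)$, if for each $\eps>0$ we have $|a|\le\lambda^\eps b$ for all large $\lambda$. Such bounds are always uniform in auxiliary variables. A quantity is \emph{small} if it is $O(\lambda^{-c})$ for some $c>0$. A set is \emph{thick} if its relative measure is $\ga1$. A smooth function is \emph{tame} if it and each of its derivatives are $\la1$. To \emph{refine} a thick set is to replace it by a thick subset. Three principles are used throughout.

\smallskip
(i) \emph{Diagonalization.} Countably many bounds that can be arranged with loss $\lambda^\eps$ for every $\eps>0$ can be arranged with $\la$, by letting $\eps$ tend to $0$ slowly. Likewise, countably many successive refinements are allowed. For each $\lambda$ one performs a finite, slowly growing number of them.

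(ii) \emph{\L ojasiewicz's inequality.} A nonzero analytic function on a connected domain satisfies $|\{|g|<\eps\}|\le C\eps^c$ on each compact set. Hence a thick set can be refined to lie in a ball of radius $\ga1$, on whose double finitely many prescribed meromorphic functions are tame.

(iii) \emph{Fubini's theorem and H\"older's inequality.} A thick subset of a product can be refined so that all of its nonempty fibers are thick. Any thick subset of its projection then has thick preimage. The set of $r$-tuples of its points lying in a common fiber is thick. So is the set of pairs of its points lying in a common cube of a given grid, among all such pairs.

\smallskip
By a partition of unity, we may suppose that $\eta$ is supported in a sufficiently small fixed ball $B_0$. For each $j$, choose analytic coordinates $x=(y,z)$ with $y=\varphi_j(x)$, which map a neighborhood of $\overline{B_0}$ onto a box. Vector fields annihilating $\varphi_j$ are called \emph{$j$-vertical}. Write $\ell_j=d\varphi_j$, and let $\K$ be the field of real meromorphic functions near $\overline{B_0}$.

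A meromorphic matrix $A_j(y,z)$ is \emph{separating} if, for generic $y$, no nonzero vector is annihilated by $A_j(y,z)$ for all $z$. By analyticity, for large $r$ each of the stacked matrices
\begin{equation}\label{stack}
\big(A_j(y,z_i)\big)_{i\le r},\qquad\big(\partial_z^\gamma A_j\big)_{|\gamma|\le r},\qquad\big((e_i\cdot\partial_z)^kA_j\big)_{i,k\le r}
\end{equation}
then has a left inverse for generic values of its variables.

In \S\ref{sec:eq}, the exponents $\alpha_0$ and $c$ are fixed before the scale $\rho=\lambda^{-\kappa}$. In \S\ref{sec:freq}, the order of choice is $\beta$, then $N$, then $\kappa$. In both sections $\kappa$ may be taken as small as we like.

\section{Two factors}\label{sec:two}

Assume from now on that $\varphi_1,\varphi_2$ have no common factor. By Frobenius' theorem, iterated brackets of their vertical coordinate fields span the tangent space at a generic point.

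A \emph{chain} starts at $x$ and moves alternately along fibers of $\varphi_2$ and of $\varphi_1$, translating the $z$ coordinates by $s_1,\dots,s_{2k}$. Let $\gamma(x,\mathbf s)$ be its endpoint. By Chow's theorem we can fix $k$ so that $\partial_{\mathbf s}\gamma$ has rank $d$ for generic $(x,\mathbf s)$. The next lemma is a standard consequence; compare \cite{CNSW}.

\begin{lemma}\label{bilinear}
There exists $c>0$ with the following property. Let $f_1,f_2$ be bounded by $1$, and suppose that $f_1=\rho\dv g$ with $\|g\|_\infty\le1$. Then for $\eta$ supported in $2B_0$,
\[
\Big|\int(f_1\circ\varphi_1)(f_2\circ\varphi_2)\,\eta\Big|\le C\|\eta\|_{C^1}\rho^c .
\]
If $\eta$ is instead the indicator function of a cube, the bound is $C\rho^c$. The indices $1,2$ may be interchanged.
\end{lemma}

\begin{proof}
Normalize $\|\eta\|_{C^1}=1$ and write the integral as $\int Tf_1\cdot f_2$. By the spectral theorem,
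\[
\|Tf_1\|_2^{2k}\le C\langle(T^*T)^kf_1,f_1\rangle=C\iint f_1(\varphi_1\gamma(x,\mathbf s))\,\overline{f_1(\varphi_1x)}\,a(x,\mathbf s)\,d\mathbf s\,dx,
\]
where $\|a\|_{C^1}\le C$. Choose a minor of order $d_1$ of $\partial_{\mathbf s}(\varphi_1\circ\gamma)$ that does not vanish identically. Where it exceeds $\eps$ in absolute value, integrate by parts once in $\mathbf s$. This gives the bound $C(\rho\eps^{-C}+\eps^c)$, and we optimize $\eps$. For a cube, smooth the indicator function and decrease $c$.
\end{proof}

Let $\mathbb E_\rho$ denote averaging over the cubes of a grid of sidelength $\rho$. Up to a constant factor, the lemma applies to $f-\mathbb E_\rho f$ for any bounded $f$.

\begin{lemma}\label{local}
Let $A_1,A_2$ be separating and let $0<\alpha_0\le\alpha\le1$. There is a constant $C$, depending on $\alpha_0$ but not on $\alpha$, with the following property. Let $g_j(y,h)\la1$ be $\alpha$-H\"older in $h$ and let $G(x,v)$ be $\alpha$-H\"older in $x$, with constants $\la1$. Let $\theta$ be a negative power of $\lambda$, and suppose that
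\[
\sum_{j=1,2}A_j(x)\,g_j(\varphi_jx,\ell_j(x)v)=G(x,v)+O^*(\theta)
\]
on a thick set $\mathcal E$ of pairs $(x,v)$ with $|v|\le1$. Put $\rho=\theta^C$. Then
\[
g_1(y,h)-g_1(\tilde y,h)\la\theta
\]
on a thick set of triples $(y,\tilde y,h)$, in which $y$ lies in the projection of $\mathcal E$ and $\tilde y$ lies in the same $\rho$-cube as $y$.
\end{lemma}

\begin{proof}
We may assume that the $A_j$ are tame. Fix $v$ and a cube $Q$ of side $\theta^{1/\alpha}$ with center $x_Q$. Set $a_j(y)=A_j(x_Q)g_j(y,\ell_j(x_Q)v)$. Partition $\R^{d_1}$ into $O^*(\theta^{-C_0})$ sets $S_w$, according to the point $w$ of a $\theta$-lattice nearest to $a_1(y)$. If $x\in Q$, $(x,v)\in\mathcal E$ and $\varphi_1x\in S_w$, then $\varphi_2x$ belongs to
\[
S_w'=\{y:\ a_2(y)+w-G(x_Q,v)=O^*(\theta)\}.
\]
The sets $S_w'$ have overlap $\la1$.

Let $S_w^0$ be the part of $S_w$ where $\mathbb E_\rho\mathbf 1_{S_w}\le\delta$. By Lemma~\ref{bilinear},
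\[
\sum_Q\sum_w|Q\cap\varphi_1^{-1}S_w^0\cap\varphi_2^{-1}S_w'|\la\delta+\rho^c\theta^{-C_0-d/\alpha}.
\]
For large $C$ and a suitable $\delta\ga1$, these points account for at most half of $\mathcal E$. Therefore, with $y=\varphi_1x$ and $h=\ell_1(x)v$, we have
\[
A_1(x)\big(g_1(y,h)-g_1(\tilde y,h)\big)\la\theta
\]
for a thick set of $(x,v,\tilde y)$. Since $\ell_1$ is surjective, for a thick set of $(y,\tilde y,h)$ this holds for a thick set of $z$. Invert the first matrix in \eqref{stack}.
\end{proof}

\section{Almost additive mappings}\label{sec:add}

Fix a precision $\theta$, a negative power of $\lambda$. In this section, mappings between Euclidean spaces are considered on balls about $0$ of radius $\la1$, and are $\la1$ there. Such a mapping $m$ is called
\begin{itemize}
\item \emph{null} if the image of each such ball is covered by $O^*(1)$ balls of radius $\theta$;
\item \emph{almost additive} if $(h,h')\mapsto m(h+h')-m(h)-m(h')$ is null;
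\item \emph{trivial} if it is the sum of a linear mapping and a null one.
\end{itemize}
A null linear mapping has norm $\la\theta$. The linear part of a trivial mapping has norm $\la1$.

An almost additive mapping that is null on a thick set $S$ is null. Indeed, by Ruzsa's covering lemma, $O^*(1)$ translates of $S-S$ cover each of the balls in question.

We use the Balog--Szemer\'edi--Gowers theorem together with Pl\"unnecke's inequality \cite{TV}, in the following form. Let $\mathbf A,\mathbf B$ be subsets of an abelian group, each with at most $n$ elements. Suppose that at least $n^2/K$ pairs have their sums in a set of size at most $Kn$. Then some $\mathbf A'\subset\mathbf A$ satisfies $|\mathbf A'|\ge(2K)^{-C}n$ and $|k\mathbf A'-l\mathbf A'|\le(2K)^{C(k+l)}n$ for all $k,l$.

\begin{lemma}\label{bsg}
Let $a_1,a_2,a_3$ be $\alpha$-H\"older with constants $\la1$, and let $S$ be a subset of the unit cube. Suppose that $a_1(y)+a_2(h)-a_3(y+h)\la\theta$ for a thick set of bounded pairs $(y,h)$ with $y\in S$. Then there is an almost additive $m$, constant on the cubes of a grid of side comparable to $\theta^{1/\alpha}$, such that $a_1-m$ is null on a thick subset of $S$.
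\end{lemma}

\begin{proof}
Round arguments to such a grid, with side the reciprocal of an integer, and round values to multiples of $\theta$. Let $\mathbf A$ be the rounded graph of $a_1$ over the cells in which $S$ is thick, and let $\mathbf B$ be the rounded graph of $a_2$. Obtain $\mathbf A'$ as above, with $K\la1$. Since $\mathbf A'$ is a graph, each fiber of $k\mathbf A'-l\mathbf A'$ has at most $|(k+1)\mathbf A'-l\mathbf A'|/|\mathbf A'|\la1$ elements.

By Ruzsa's lemma, the projections of $O^*(1)$ sets $\mathbf A'-\mathbf A'+(h_i,0)$ cover the cells of the unit cube. On each cell, let $m$ be the second coordinate of a point of one of these sets lying over that cell. Extend $m$ periodically. The additive defects of $m$, and the values of $a_1-m$ over $\mathbf A'$, lie in $O^*(1)$ of the fibers just estimated, up to rounding.
\end{proof}

For an almost additive $m$ of one real variable, and $u\la1$, set
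\[
\mathsf L_um(t)=u\,m(t),\qquad\mathsf R_um(t)=m(ut).
\]
Write $\equiv$ for equality modulo trivial mappings. These operators commute and respect $\equiv$. They are multiplicative in $u$, and are additive in $u$ modulo null mappings. The next lemma excludes approximate derivations.

\begin{lemma}\label{ring}
Let $m,m'$ be almost additive. If $\mathsf R_um+\mathsf L_um'\equiv0$ for all $u$ in a thick subset $S$ of a bounded interval, then $m\equiv m'\equiv0$.
\end{lemma}

\begin{proof}
The relation persists for $u\in S-S$. Let $0\le b\le2$. By Cauchy-Schwarz, the set of $(u_2,u_3,u_4)\in S^3$ with $u_2+b(u_3-u_4)\in S$ is thick. Hence there exists $w$ with $|w|\ga1$ and $w,bw\in S-S$. It follows that $\mathsf R_{bw}m\equiv\mathsf L_b\mathsf R_wm$. Applying $\mathsf R_{1/w}$ gives
\[
m(bt)-b\,m(t)=\delta(b)\,t+\text{null}
\]
for \emph{every} $b\in[0,2]$, uniformly, with $\delta(b)\la1$.

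Since null linear mappings are $\la\theta$, we have $\delta(1)\la\theta$ and $\delta(b+b')-\delta(b)-\delta(b')\la\theta$. Thus $2\delta(b)=\delta(2b\bmod1)+O^*(\theta)$ on $[0,1]$. Taking the supremum over $b$ shows that $\delta\la\theta$ there.

So $t\mapsto m(bt)-b\,m(t)$ is null for each $b\in[0,1]$. By pigeonholing, there exist $t,t'\in[0,1]$ with $|t-t'|\ga1$ such that
\[
m(bt)-m(bt')=b\,(m(t)-m(t'))+O(\theta)
\]
for a thick set of $b$. The almost additive mapping $b\mapsto m(b(t-t'))-b(m(t)-m(t'))$ is null on this set, and hence is null. Therefore $m\equiv0$. Choosing $u\in S$ with $|u|\ga1$ gives $m'\equiv0$.
\end{proof}

\begin{lemma}\label{separate}
Let $m$ be almost additive, and constant on the cubes of a grid of side at least $\lambda^{-C}$. Let the matrix $A(z)$ and the vector $b(z)$ be tame on the double of a ball of radius $\ga1$. Suppose that $t\mapsto A(z)m(tb(z))$ is trivial for all $z$ in a thick subset $S$ of that ball.

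Then, given $r$, there is a thick set of $(z,e)\in S\times\{|e|\le1\}$ for which the mappings
\[
t\mapsto\big((e\cdot\partial)^kA\big)(z)\,m(tb(z)),\qquad0\le k\le r,
\]
are trivial with precision $\theta^{1/2}$.
\end{lemma}

\begin{proof}
Put $\eps=\theta^{1/(2r)}$. For a thick set of $(z,e)$ with $z\in S$, we have $z+\eps ue\in S$ for a thick set of $u\in[-1,1]$. Expand $A$ and $b$ at $z+\eps ue$ in powers of $u$. Go to so high an order that the remainders are smaller than $\theta$ and than $\lambda^{-C-1}$; they then contribute null mappings. We obtain a finite sum
\[
\sum_{k,l}\mathsf L_u^k\mathsf R_u^l\,m_{kl}\equiv0,\qquad
m_{kl}(t)=\frac{(\eps e\cdot\partial)^kA(z)}{k!}\;m\Big(t\,\frac{(\eps e\cdot\partial)^lb(z)}{l!}\Big).
\]

Let $n\ge1$ be the largest value of $k+l$ in the sum. Take $n$ successive differences in $u$. For a thick set of increments $(u_1,\dots,u_n)$ this gives
\[
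\sum_{P\subset\{1,\dots,n\}}|P|!\,(n-|P|)!\prod_{i\in P}\mathsf L_{u_i}\prod_{i\notin P}\mathsf R_{u_i}\;m_{|P|,n-|P|}\equiv0 .
\]
Apply Lemma~\ref{ring} in $u_n$, then in $u_{n-1}$, and so on. It follows that $m_{kl}\equiv0$ whenever $k+l=n$. Delete these terms and repeat. Thus every $m_{k0}$ is trivial. Finally, divide by $\eps^k$.
\end{proof}

\section{The two term equation}\label{sec:eq}

Let $A_1,A_2$ be separating matrices. We study the equation
\begin{equation}\label{eq}
A_1(x)\,\xi_1(\varphi_1x)+A_2(x)\,\xi_2(\varphi_2x)=G(x)
\end{equation}
for vector valued unknowns $\xi_1,\xi_2$.

\subsection{Formal solutions}
Let $\mathcal F_j$ be the $\K$-vector space whose basis consists of symbols $\partial^w\xi_j$. There is one symbol for each component of $\xi_j$ and each word $w$ in $1,\dots,d_j$. We do not assume that derivatives commute. For a meromorphic vector field $v$, define $D_v$ by Leibniz's rule and by
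\[
D_v\,\partial^w\xi_j=\sum_i(v\varphi_{j,i})\,\partial^{iw}\xi_j .
\]
Let $\mathcal I$ be the smallest subspace of $\mathcal F_1\oplus\mathcal F_2$ that contains the components of $A_1\xi_1+A_2\xi_2$ and is invariant under all $D_v$. Set $\Q=(\mathcal F_1\oplus\mathcal F_2)/\mathcal I$.

\begin{lemma}\label{finite}
Each $\mathcal F_j$ maps onto $\Q$, and $\dim_\K\Q<\infty$.
\end{lemma}

\begin{proof}
Let $F_j^k\subset\Q$ be spanned by the $\partial^w\xi_j$ with $|w|\le k$. Differentiate the equation along fibers of $\varphi_1$, and invert the second matrix in \eqref{stack}. This gives $F_1^0\subset F_2^r$. Further differentiation, and symmetry, give
\begin{equation}\label{filt}
F_1^k\subset F_2^{k+r},\qquad F_2^k\subset F_1^{k+r}.
\end{equation}
The first assertion follows.

On $M_j=\bigoplus_kF_j^k/F_j^{k-1}$, each $D_v$ induces a $\K$-linear operator $\sigma_j(v)$ of degree one. Let $\mathcal A_j$ be the $\K$-algebra generated by these operators. Call a $\K$-subspace $\Delta$ of vector fields \emph{$j$-nilpotent} if $\sigma_j(\Delta)$ generates a nilpotent ideal of $\mathcal A_j$. Equivalently, there exists $N$ such that $D_{v_n}\cdots D_{v_1}F_j^k\subset F_j^{k+n-1}$ for all $k$, whenever at least $N$ of the $v_i$ lie in $\Delta$.

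Suppose that $\Delta$ is $j$-nilpotent, and that at least $(2r+1)N$ of the $v_i$ lie in $\Delta$. Cutting the product into consecutive blocks shows that it maps $F_j^k$ into $F_j^{k+n-2r-1}$. By \eqref{filt}, the two notions of nilpotence therefore coincide. Sums of nilpotent ideals are nilpotent, so there is a largest nilpotent $\Delta$. It contains every $j$-vertical field $Z$, for $j=1,2$, because $\sigma_j(Z)=0$.

Let $Z$ be $j$-vertical. Then $D_Z$ preserves each $F_j^k$, and $[D_Z,D_v]=D_{[Z,v]}$ on $\mathcal F_j$. Commutation with $D_Z$ thus defines a derivation $\delta$ of the ring $\mathcal A_j$, with $\delta\sigma_j(v)=\sigma_j([Z,v])$. We use the classical argument that derivations preserve nilpotence. Let $\mathfrak a$ be the ideal generated by $\sigma_j(\Delta)$, with $\mathfrak a^N=0$. Applying $\delta^N$ to $a_1\cdots a_N=0$, where $a_i\in\mathfrak a$, shows that $N!\,\delta a_1\cdots\delta a_N\in\mathfrak a$. So the ideal $\mathfrak a+\delta\mathfrak a$ is nilpotent, and $[Z,\Delta]\subset\Delta$.

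Consequently $\Delta$ contains all iterated brackets of vertical fields, and hence all vector fields. Therefore $F_1^{k}=F_1^{k-1}$ for all large $k$.
\end{proof}

\subsection{Approximate solutions}

\begin{proposition}\label{rigid}
Let $G$ be tame on a ball of radius $\ga1$, and let $\xi_j\la1$ be measurable. Suppose that \eqref{eq} holds with small error on a thick subset $E$ of that ball. Then there is a tame function on $\R^{d_1}$ that agrees with $\xi_1$, up to a small error, on a thick subset of $\varphi_1(E)$.
\end{proposition}

\begin{proof}
We refine $E$ repeatedly. Before each refinement of $\varphi_j(E)$ we arrange that the fibers of $E$ are thick, as in \S\ref{sec:conv}(iii). The scales are $\rho=\lambda^{-\kappa}$, with $\kappa$ rational and sufficiently small. At each scale we retain only one class of $\rho$-cubes modulo $2$. Points of $\varphi_j(E)$ at distance less than $\rho$ then lie in the same cube.

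\emph{Step 1: H\"older continuity.} Apply Lemma~\ref{local} with $g_j=\xi_j$, and fix a suitable $\tilde y$ in each cube. We obtain $\alpha_0>0$ such that, after refinement, $\xi_j$ has oscillation $\la\rho^{\alpha_0}$ on $\varphi_j(E)$ in each $\rho$-cube. Do this at every scale. For $\alpha=\alpha_0$ and some $M\la1$, we then have
\[
|\xi_j(y)-\xi_j(\tilde y)|\le M|y-\tilde y|^\alpha+\text{small}\qquad\text{on }\varphi_j(E).
\]
Replace each component of $\xi_j$ by $\inf_{\tilde y\in\varphi_j(E)}(\xi_j(\tilde y)+M|y-\tilde y|^\alpha)$. This is a small change on $\varphi_j(E)$. It makes $\xi_j$ globally $\alpha$-H\"older, with constant $\la1$.

\emph{Step 2: affine approximation.} Suppose that both $\xi_j$ are $\alpha$-H\"older in this sense, with $\alpha_0\le\alpha\le1$. We claim that there exists $c>0$, independent of $\alpha$, such that after refinement
\begin{equation}\label{affine}
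\xi_j(\tilde y)-\xi_j(y)-s_\rho(y)(\tilde y-y)\la\rho^{\alpha+c},\qquad s_\rho\la\rho^{\alpha-1},
\end{equation}
at every scale, for $y,\tilde y\in\varphi_j(E)$ with $|y-\tilde y|<\rho$. Here $s_\rho(y)$ is a linear mapping, depending also on $j$.

Put $g_j(y,h)=\rho^{-\alpha}(\xi_j(y+\rho h)-\xi_j(y))$. If $x$ and $x+\rho v$ belong to $E$, subtracting the two instances of \eqref{eq} gives
\begin{equation}\label{derived}
\sum_jA_j\,g_j(\varphi_jx,\ell_jv)=\rho^{1-\alpha}\Big(\partial_vG-\sum_j(\partial_vA_j)\,\xi_j(\varphi_jx)\Big)+O^*(\rho^\alpha).
\end{equation}
The set of such $(x,v)$ is thick. The main term on the right is linear in $v$ and $\alpha$-H\"older in $x$. Apply Lemma~\ref{local} with $\theta=\rho^{1/C}$, where $C\ge1/\alpha_0$. It gives
\[
\xi_j(y+\rho h)-\xi_j(y)-\xi_j(\tilde y+\rho h)+\xi_j(\tilde y)\la\rho^\alpha\theta
\]
for a thick set of $(y,\tilde y,h)$.

Fix $\tilde y$ in each cube, rescale the cube to unit size, and apply Lemma~\ref{bsg}. After refinement, each cube meeting $\varphi_j(E)$ carries an almost additive mapping $m_j$. On $\varphi_j(E)$, this differs by a null mapping from $\rho^{-\alpha}\xi_j$, rescaled and with a constant subtracted.

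Now use \eqref{derived} for the refined set $E$, with $|v|$ less than a small constant. An almost additive mapping that is null on a thick set is null. So after one more refinement,
\begin{equation}\label{triv}
v\mapsto A_1(x)\,m_1(\ell_1(x)v)+A_2(x)\,m_2(\ell_2(x)v)\quad\text{is trivial for each }x\in E.
\end{equation}
Here $m_j$ depends on $x$ only through $\varphi_jx$.

Call a meromorphic vector field $v$ \emph{good for $j$} if $t\mapsto m_j(t\ell_j(x)v(x))$ is trivial for all $x\in E$, after refining $E$ and replacing $\theta$ by a fixed positive power of itself. The good fields have the following three properties.

(a) Every $j$-vertical field is good for $j$.

(b) A field that is good for one index is good for the other. Suppose that $v$ is good for $2$. By \eqref{triv}, $t\mapsto A_1(y,z)m_1(t\,\ell_1v(y,z))$ is trivial on $E$. For fixed $y$, the mapping $m_1$ does not depend on $z$, so Lemma~\ref{separate} applies. Inverting the third matrix in \eqref{stack} shows that $v$ is good for $1$. The converse is symmetric.

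(c) If $v$ is good for $j$, then so is $[\partial_{z_i},v]$, where $(y,z)$ are the coordinates attached to $\varphi_j$. Indeed, $\ell_j[\partial_{z_i},v]=\partial_{z_i}(\ell_jv)(y,z)$ is a linear combination of the vectors $(\ell_jv)(y,z^{1}),\dots,(\ell_jv)(y,z^{r})$, with coefficients meromorphic in all the variables. These points can be taken in $E$, with coefficients $\la1$, by \S\ref{sec:conv}(ii),(iii).

A fixed number of applications of (a)--(c) produces a frame of good fields. Thus $m_1,m_2$ are trivial with precision $\rho^c$. In each cube, retain the points at which the null part takes its most popular value. This proves \eqref{affine}.

\emph{Step 3: differentiability.} By \eqref{affine}, $\xi_j$ has oscillation $\la\rho^{\alpha+c}$ at scale $\rho^{1+c}$. As in Step 1, we may therefore replace $\alpha$ by $(\alpha+c)/(1+c)$. After finitely many repetitions, $\alpha+c=1+2c'$ with $c'>0$.

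Retain only those points near which $\varphi_j(E)$ is thick at every scale. Comparing \eqref{affine} at two scales gives $s_\rho-s_{\rho'}\la\rho^{c'}$ for $\rho^{1+c'}\le\rho'\le\rho$. Let $\xi_j'=s_{\rho_*}$ for one fixed scale $\rho_*$. Chaining these comparisons gives $\xi_j'-s_\rho\la\rho^{c'}$ at every scale $\rho\ge\rho_*$. Since $\kappa$ can be arbitrarily small, $\xi_j'\la1$. Moreover,
\begin{equation}\label{deriv}
\xi_j(\tilde y)-\xi_j(y)-\xi_j'(y)(\tilde y-y)\la|\tilde y-y|^{1+c'}+\text{small}\qquad\text{on }\varphi_j(E).
\end{equation}

Derivatives in the sense of \eqref{deriv} obey the product and chain rules. They are unaffected by small perturbations. The derivative of a small function is small at any point near which its domain is thick at every scale. So, after refinement, \eqref{eq} may be differentiated with small error.

The pairs $(\xi_j,\xi_j')$ then satisfy a system of the same type, consisting of \eqref{eq} and its first derivatives. Its matrices are separating, because they are triangular and the $\ell_j$ are surjective. Iterating Steps 1--3, we obtain functions $\partial^w\xi_j\la1$ up to any prescribed order. Any prescribed finite set of elements of $\mathcal I$, evaluated on these functions, is tame plus small on a thick set $E$.

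\emph{Step 4: propagation along chains.} By Lemma~\ref{finite}, $\Q$ has a basis $J_1$ consisting of symbols $\partial^w\xi_1$, and a basis $J_2$ consisting of symbols $\partial^w\xi_2$. Hence on $E$, up to small errors,
\[
J_2\circ\varphi_2=L\cdot(J_1\circ\varphi_1)+G_1,\qquad\xi_1\circ\varphi_1=L_0\cdot(J_1\circ\varphi_1)+G_0,
\]
where $L^{\pm1},L_0,G_0,G_1$ are tame on a ball whose concentric half contains $E$. Put $J=J_1\circ\varphi_1$. This function is constant on fibers of $\varphi_1$. If $x,\tilde x\in E$ lie on one fiber of $\varphi_2$, then
\[
J(\tilde x)=L(\tilde x)^{-1}\big(L(x)J(x)+G_1(x)-G_1(\tilde x)\big)+\text{small}.
\]

Repeated use of \S\ref{sec:conv}(iii) shows that the chains $(x,\mathbf s)$ with all vertices in $E$ form a thick set. By \S\ref{sec:conv}(ii), we may assume that a fixed minor of order $d$ of $\partial_{\mathbf s}\gamma$ is $\ga1$ on this set. Fix $x$ and the variables not involved in that minor. Restrict the other $d$ variables to a ball of radius $\ga1$ on which $\gamma$ has a tame inverse. All this can be done so that a thick set of parameters remains.

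Along these chains, $J(\gamma)$ is a tame function of the parameters, up to a small error. Thus $J$, and with it $\xi_1\circ\varphi_1$, is tame plus small on a thick subset of $E$. Fix a suitable $z$ and multiply by a cutoff function.
\end{proof}

\section{Lowering the covariant frequency}\label{sec:freq}

Assume Hypothesis~\ref{hyp}. Let $V_b$ be the $3$-vertical coordinate fields, and let $j\in\{1,2\}$. Among the vector fields $y\mapsto(\ell_jV_b)(y,z)$, indexed by $b$ and $z$, choose a maximal generically independent family $W_{j,a}$. Then
\[
\ell_jV_b=\sum_aA_{j,ba}\,W_{j,a}\circ\varphi_j .
\]
The matrix $A_j$ is separating, because its rows at the chosen values of $z$ include the standard basis. By Cramer's rule its denominators depend only on $y$.

The fields $W_{j,a}$ involve only the $y'$ directions. By Hypothesis~\ref{hyp} and Frobenius' theorem, their brackets generically span all of those directions. Extend them to compactly supported smooth fields, still in the $y'$ directions. We often omit the index $j$.

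\subsection{Connections}
A function with bounded support is \emph{$\lambda$-smooth} if $\partial_{y'}^\gamma f\la\lambda^{|\gamma|}$ for all $\gamma$, including $\gamma=0$. A \emph{connection} is a real vector valued function $\omega=(\omega_a)$ such that $\omega/\lambda$ is tame. It defines skew-adjoint operators
\[
\nabla_a=W_a+\tfrac12\dv W_a-i\omega_a .
\]
An iterated bracket $I$ of these, of length $|I|$, has the same form $\nabla_I=W_I+\frac12\dv W_I-i\omega_I$. Here $\omega_{[I,I']}=W_I\omega_{I'}-W_{I'}\omega_I$.

Fix $f_3\la1$. We say that $\mathcal S(\mu)$ holds if there exist a tame $\eta$ supported in $B_0$, connections $\omega_1,\omega_2$, and $\lambda$-smooth functions $f_1,f_2$, such that
\[
\|\nabla_af_j\|_2\la\mu\qquad\text{and}\qquad|\T(f_1,f_2,f_3)|\ga1 .
\]
The goal of this section is the following.

\begin{proposition}\label{step}
If $0<\beta\le1$ and $\mathcal S(\lambda^\beta)$ holds, then $\mathcal S(\lambda^{\beta'})$ holds for some $\beta'<\beta$.
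\end{proposition}

Put $\mu=\lambda^\beta$ and fix $N\ge20/\beta$. Let $\mathbb G$ be the free nilpotent group of step $N$ with generators $X_a$. Use exponential coordinates $u=(u_I)$ with respect to a basis of brackets $X_I$. For $t\le\lambda^{-\beta/2}$ and $u\la1$, define
\[
\pi_t(u)=\exp\Big(\sum_It^{|I|}u_I\nabla_I\Big).
\]
These operators are unitary, preserve $\lambda$-smoothness, and move supports by $O^*(t)$. For $\lambda$-smooth $f$,
\begin{equation}\label{bch}
\pi_t(u)\pi_t(u')f=\pi_t(uu')f+O(\lambda^{-8})
\end{equation}
in the supremum norm, together with first derivatives in $u$. To see this, regard $\nabla_a$ as the tame vector field $W_a+\frac12\dv W_a\,\partial_p-\lambda^{-1}\omega_a\partial_q$, acting on $e^{p+i\lambda q}f$. By the Campbell--Hausdorff formula \cite{RS}, the two flows differ by $O^*(t^{N+1})$, and neither moves $y''$. In particular $t^{|I|}\nabla_I\pi_t(u)f$ is, up to the same error, the derivative of $u\mapsto\pi_t(u)f$ along a right invariant field.

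Fix an even $\phi\in C_0^\infty(\mathbb G)$ with $\phi\ge0$ and $\int\phi=1$. The operator $P_t=\int\phi(u)\pi_t(u)\,du$ is self-adjoint. For $\lambda$-smooth $f$ and bounded $u$,
\begin{equation}\label{poinc}
\|\nabla_IP_tf\|_\infty\la t^{-|I|},\qquad\|\pi_t(u)f-f\|_2\le Ct\max_a\|\nabla_af\|_2+\lambda^{-7}.
\end{equation}
The first bound follows by integration by parts in $u$. It is trivial for $|I|\ge N$, since $\nabla_If\la\lambda$. The second holds because $u$ is a product of boundedly many factors $\exp(sX_a)$ with $s$ bounded \cite[Lemma 1.40]{FS}.

Call a $\lambda$-smooth function \emph{regular} if $\|\nabla_If\|_\infty\la\mu^{|I|}$ for all $I$. By \eqref{poinc}, the functions in $\mathcal S(\mu)$ may be taken to be regular. One replaces $f_j$ by $P_rf_j$, where $r\mu\ga1$ is so small that $\T$ changes by less than half.

Write $w=\prod_{j=1}^3f_j\circ\varphi_j$ and $G=\sum_{j=1,2}A_j\,\omega_j\circ\varphi_j$. To \emph{shrink} is to multiply $\eta$ by a tame cutoff supported in a ball of radius $\ga1$, keeping $|\int\eta w|\ga1$. This is possible by a partition of unity. After shrinking, we may assume that the $A_j$ are tame. For regular $f_1,f_2$ we then have $V_bw-iG_bw\la\mu$.

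\begin{lemma}\label{stationary}
Let $\mu\ge1$, $w\la1$, and $|\int\eta w|\ga1$ with $\eta$ tame. Let $G/\lambda$ and $\Omega/\lambda$ be tame, with $G$ real. Suppose that $V_bw-iG_bw\la\mu$ for all $b$, and that $\Omega w\la\mu$. Then after shrinking, $G/\mu$ and $\Omega/\mu$ are tame on the doubled ball.
\end{lemma}

\begin{proof}
Fix $\kappa>0$. Choose a ball of radius $r=\lambda^{-\kappa}$ on which the localized integral, divided by $r^d$, is $\ga1$. On the doubled ball, $G$ and $\Omega$ are within $O(1)$ in $C^1$ of polynomials of bounded degree. Since $|w|\ga1$ on a relatively thick set, Remez's inequality gives $\Omega\la\mu$ there.

Let $M$ be the supremum of $|G|$ on the doubled ball, and suppose that $M\ge\mu\lambda^{3\kappa}$. Then $|\nabla G|\le CM/r$. By Remez's inequality, the set where $|G|\le2M\lambda^{-\kappa/2}$ has small relative measure. Off this set, integrate by parts with the field $|G|^{-2}\sum G_bV_b$, using a smooth cutoff in $G$. The normalized integral is then $\la\lambda^{\kappa/2}\mu/M+\lambda^{2\kappa}/M+\text{small}$. This is small, a contradiction.

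Now let $\kappa\to0$ by diagonalization. Bounds for derivatives follow by interpolating with the tameness of $G/\lambda$ and $\Omega/\lambda$.
\end{proof}

We may therefore assume that $G/\mu$ is tame near the support of $\eta$.

\subsection{Approximate eigenfunctions}
Let $\kappa>0$ be sufficiently small, and set
\[
t=\lambda^\kappa/\mu,\qquad\theta=\lambda^{-(N+2)\kappa},\qquad\rho=\theta^C,
\]
where $C$ is a large constant and $t\le\rho^2$. A \emph{packet} on a $\rho$-cube $Q$ is a $\lambda$-smooth function $g$, supported in $3Q$, such that
\[
\|(\nabla_a-i\zeta_a)g\|_2\la t^{-1}|Q|^{1/2}
\]
for all $a$, for some constant real vector $\zeta\la\mu$.

\begin{lemma}\label{packet}
Suppose that $f_1,f_2$ are regular and $|\T|\ga1$. Then for each cube $Q$ in a family with thick union, there is a packet $g_Q$ supported in $2Q$ with $|\langle f_1,g_Q\rangle|\ga|Q|$. The same holds for $f_2$.
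\end{lemma}

\begin{proof}
\emph{Step 1: removal of $f_3$ and $f_2$.} Write $x+\tau$ for the flow of $\sum\tau_bV_b$, and put $u_j=f_j\circ\varphi_j$. Average over $|\tau|\le t$ and apply Cauchy-Schwarz to remove $f_3$. For a tame $\eta_1$ and a thick set of $|\tau|\le2t$, we obtain
\begin{equation}\label{cs}
\Big|\int\eta_1(x)\prod_{j=1,2}u_j(x+\tau)\,\overline{u_j(x)}\,dx\Big|\ga1 .
\end{equation}

For a constant vector $\nu\la t$, put $L=\nu\cdot\nabla$. Expand $e^{-sL}\nabla_ae^{sL}$ to order $N$ in $s$. Regularity gives
\begin{equation}\label{ad}
\|\nabla_ae^{L}f_j\|_\infty\la\sum_{k<N}t^k\mu^{k+1}+t^N\lambda\la\lambda^{N\kappa}\mu .
\end{equation}
Let $x$ lie in a cube of side $\theta$ with center $x_0$. Put $\nu_j=A_j(x_0)^{T}\tau$ and
\[
\Theta_j(s)=\int_0^s\tau\cdot(A_j\,\omega_j\circ\varphi_j)(x+s'\tau)\,ds'.
\]
Consider the function
\[
s\mapsto e^{-i\Theta_j(s)}\big(e^{(1-s)\nu_j\cdot\nabla}f_j\big)(\varphi_j(x+s\tau)).
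\]
Its derivative is $\la\theta t\lambda^{N\kappa}\mu+t$, by \eqref{ad}, and this is small. Therefore
\[
u_j(x+\tau)=e^{i\Theta_j(1)}\big(e^{\nu_j\cdot\nabla}f_j\big)(\varphi_jx)+\text{small}.
\]

The sum $\Theta_1(1)+\Theta_2(1)$ is an integral of $\tau\cdot G$, so its gradient in $x$ is $\la\lambda^\kappa$. Thus it is constant on the cube up to a small error, as is $\eta_1$. On each cube, \eqref{cs} has now become a bilinear form in the functions $e^{\nu_j\cdot\nabla}f_j\cdot\overline{f_j}$. By Lemma~\ref{bilinear}, the first of these may be replaced by its average $\mathbb E_\rho$. By \eqref{ad} and Duhamel's formula, we may then replace $x_0$ by $x$ in $\nu_1$.

Put $\nu(y,z,\tau)=A_1(y,z)^T\tau$. Give $L^2$ the measure $dy/|Q|$, where $Q$ is the $\rho$-cube containing $y$. Let $v=\chi_Qf_1$, where $\chi_Q$ is a smooth approximation to $\mathbf 1_Q$ with a sufficiently thin transition layer, of width $\ga\rho$. We have shown that for a thick set of $y$,
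\begin{equation}\label{coef}
\mathbb E_{z,\tau}\,|\langle e^{\nu(y,z,\tau)\cdot\nabla}v,v\rangle|^2\ga1 .
\end{equation}
Also $\|v\|\la1$ and $\|\nabla_av\|\la\mu$.

\emph{Step 2: an almost invariant subspace.} Conjugation by $e^{\nu\cdot\nabla}$, averaged over $(z,\tau)$, acts on Hilbert--Schmidt operators. It is self-adjoint, since $\tau$ is symmetrically distributed. The left side of \eqref{coef} is its quadratic form at $v\otimes\bar v$. By the spectral theorem, for each fixed even $n$,
\[
\mathbb E\,|\langle e^{\nu^1\cdot\nabla}\cdots e^{\nu^n\cdot\nabla}v,v\rangle|^2\ga1,
\]
where $\nu^i=\nu(y,z_i,\tau_i)$ are independent.

The vectors $\nu(y,z,\tau)$ include multiples of each standard basis vector. So for large $n$, the mapping $(z_i,\tau_i/t)_i\mapsto\prod_i\exp(\nu^i\cdot X/t)\in\mathbb G$ is generically a submersion. Use \S\ref{sec:conv}(ii) and \eqref{bch}. For a thick set of $y$, we find that $|\langle\pi_t(u)v,v\rangle|\ga1$ on a thick set of $u\la1$.

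Take a tame $\phi_1\ge0$ that equals $1$ on this set and is supported in a ball of radius $\la1$. Define the positive operator
\[
\mathcal K=\int\phi_1(u)\;\pi_t(u)v\otimes\overline{\pi_t(u)v}\;du .
\]
Then $\operatorname{tr}\mathcal K\la1$ and $\langle\mathcal Kv,v\rangle\ga1$. As in \eqref{poinc}, integration by parts gives $\|[\nabla_I,\mathcal K]\|\la t^{-|I|}$.

Choose $\delta\ga1$ with $\langle\mathcal Kv,v\rangle\ge2\delta\|v\|^2$. Only $O^*(1)$ eigenvalues exceed $\delta/2$, so the spectrum has a gap of length $\ga1$ in $[\delta/2,\delta]$. Let $\Pi$ be the spectral projection above this gap. It has rank $\la1$, and $\|\Pi v\|\ga1$. Unit vectors in its range have the form $\mathcal Kv'$ with $\|v'\|\la1$, so they are $\lambda$-smooth and supported in $2Q$. The gap and the commutator bound give
\[
\|(1-\Pi)\nabla_I\Pi\|\la t^{-|I|}.
\]
Hence the skew-Hermitian matrices $H_I=t^{|I|}\Pi\nabla_I\Pi$ satisfy
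\begin{equation}\label{lie}
[H_I,H_{I'}]=H_{[I,I']}+O^*(1).
\end{equation}
Moreover $H_I\la t^{|I|}\lambda\le1$ for $|I|\ge N$.

\emph{Step 3: diagonalization of the matrices.} We show by descending induction that $H_I\la1$ for $|I|\ge2$. Suppose that this is known for all longer brackets. By \eqref{lie}, $[H_I,H_{I'}]\la1$ for every $I'$. Group the eigenvalues of $H_I$ into clusters of diameter $\la1$, separated by distances at least $1$. In the corresponding block decomposition, the off-diagonal blocks of every $H_{I'}$ are $\la1$.

Now $H_I=[H_{I'},H_{I''}]+O^*(1)$ for some $I',I''$. The trace of a diagonal block of this commutator involves only off-diagonal blocks, so it is $\la1$. Thus each cluster lies within $O^*(1)$ of $0$, which completes the induction.

In particular $[H_a,H_{a'}]\la1$. Cluster the eigenvalues of the first $H_a$. The others are block diagonal up to $O^*(1)$, and their diagonal blocks commute up to $O^*(1)$. Repeat this inside each block. We obtain an orthogonal decomposition of the range of $\Pi$ into subspaces, on each of which $H_a=it\zeta_a+O^*(1)$ for all $a$.

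The projection $g$ of $v$ onto one of these subspaces has $\langle g,v\rangle=\|g\|^2\ga1$. It satisfies $\|(\nabla_a-i\zeta_a)g\|\la t^{-1}$. Pairing with $v$ shows that $\zeta\la\mu$. Take $g_Q=\chi_Qg$.
\end{proof}

A \emph{train} is a sum of packets $g_Q$ for which the cubes $3Q$ are disjoint. A train satisfies $\|\nabla_af\|_2\la\mu$.

\begin{lemma}\label{train}
In $\mathcal S(\mu)$, the function $f_1$ may be replaced by a train $\sum g_Q$, over cubes with thick union, such that each $\T(g_Q,f_2,f_3)$ is positive and $\ga|Q|$. The same holds for $f_2$.
\end{lemma}

\begin{proof}
Write $\T(f,f_2,f_3)=\langle f,F\rangle$, where $F\la1$. Let $\Phi$ be convolution in $y'$ with an even approximate identity of width $\eps$. Choose $r$ with $1\ge r\mu\ga1$, and then $\eps$ with $1\ge\eps\lambda\ga1$, so that $\langle\Phi P_rf_1,F\rangle$ is close to $\langle f_1,F\rangle$. Then $\|P_r\Phi F\|_2\ga1$.

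The commutators $[\nabla_I,\Phi]$ have norm $\la1$ on $L^2$ and on $L^\infty$, as one sees from their kernels. So $\Phi$ preserves regular functions and packets. Hence $h=\Phi P_r^2\Phi F$ is regular, and
\[
\T(h,f_2,f_3)=\|P_r\Phi F\|_2^2\ga1 .
\]
Apply Lemma~\ref{packet} to $h$ and a regularization of $f_2$. We get packets $g_Q$ with $|\langle F,\Phi P_r^2\Phi g_Q\rangle|\ga|Q|$.

Replacing $\omega$ by $\omega+\zeta$ multiplies $\pi_r(u)$ by a scalar. Apply \eqref{poinc} with this shifted connection. Since $r/t$ is small, $P_r^2\Phi g_Q$ equals a bounded multiple of $\Phi g_Q$, up to an error that is small in $L^2(dy/|Q|)$. Therefore $|\langle F,\Phi^2g_Q\rangle|\ga|Q|$. Multiply the packets $\Phi^2g_Q$ by unimodular constants, and retain one class of cubes modulo $4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
Apply Lemma~\ref{train} to $f_2$, and then to $f_1$. Let $\zeta_j(y)$ be the vector $\zeta$ of the packet whose cube $3Q$ contains $y$. Put
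\[
H=G+\sum_{j=1,2}A_j\,\zeta_j\circ\varphi_j .
\]
Then $V_bw-iH_bw$ is $\la t^{-1}$ in $L^1$ near the support of $\eta$. On the region determined by any pair of packets, $H/\mu$ is tame.

Let $\mu_1=\mu\lambda^{-\kappa/2}$. Where $|H|\ge\mu_1$, integrate by parts with the field $|H|^{-2}\sum H_bV_b$ and a smooth cutoff in $H/\mu_1$. The contribution of that region is $\la(t\mu_1)^{-1}+\mu\mu_1^{-2}$, which is small. Consequently $|H|\le2\mu_1$ on a thick subset $E$ of the support of $\eta w$.

Apply Proposition~\ref{rigid} with $\xi_j=\zeta_j/\mu$ and right-hand side $-G/\mu$. It gives a real tame function $\tilde\xi$ that is within a small error of $\xi_1$ on a thick subset of $\varphi_1(E)$. Retain only those packets of $f_1$ whose cubes $3Q$ meet this subset. Their union is thick, and their contributions are positive, so $|\T|\ga1$ still holds. On these cubes $\xi_1-\tilde\xi$ is small. Hence for the connection $\omega_1+\mu\tilde\xi$, the new function satisfies $\|\nabla_af_1\|_2\le\mu\lambda^{-c}$ for some $c>0$.

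This new $f_1$ is still a train for the old connection. Apply Lemma~\ref{train} once more to $f_2$, and repeat the argument with the indices interchanged.
\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

\begin{proposition}\label{final}
Suppose that $\mathcal S(\lambda)$ holds. Then along a subsequence there exist a resonance $(F_j)$ in a ball of radius $\ga1$, a tame $\psi$ supported in that ball, and $a_1,a_2\la1$, such that the left side of \eqref{corr} is $\ga1$. Moreover, each $F_j/\lambda$ is tame.
\end{proposition}

\begin{proof}
Consider the infimum of those $\beta>0$ for which $\mathcal S(\lambda^\beta)$ holds along some subsequence. If positive, it is attained, by diagonalization. This would contradict Proposition~\ref{step}. So the infimum is $0$. Regularizing and diagonalizing again, we obtain data with $|\T|\ga1$ and
\begin{equation}\label{flat}
\|\nabla_If_j\|_\infty\la1\qquad\text{for all }I.
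\end{equation}
We shall shrink several times, without further comment.

\emph{The connections are nearly flat.} Choose brackets $I_1,\dots,I_{n_j}$ for which the $W_{I_k}$ form a tame frame for the $y'$ directions, with tame inverse. Define a one-form $\tilde\omega$ in $dy'$ by $\tilde\omega(W_{I_k})=\omega_{I_k}$. Subtract from any $\nabla_I$ the combination of the $\nabla_{I_k}$ having the same first order part. By \eqref{flat},
\[
(\omega_I-\tilde\omega(W_I))\,f_j\la1 .
\]
By Lemma~\ref{stationary} with $\mu=1$, we may assume that $G$ is tame, and that so are finitely many of these differences.

For $I=[I_k,I_l]$ the difference equals $d_{y'}\tilde\omega(W_{I_k},W_{I_l})$. Poincar\'e's lemma therefore gives real functions $\psi_j$ such that $\psi_j/\lambda$ and $W_a\psi_j-\omega_{j,a}$ are tame. Since $G$ is tame,
\begin{equation}\label{approx}
V_b(\psi_1\circ\varphi_1+\psi_2\circ\varphi_2)\quad\text{is tame for each }b.
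\end{equation}

\emph{Correction to an exact resonance.} Regard $F_1,F_2$ as unknown scalar functions. Consider the linear differential expressions in the quantities $W_aF_j$, with coefficients in $\K$. Let $\Q'$ be this space, modulo the differential consequences of the equations $V_b(F_1\circ\varphi_1+F_2\circ\varphi_2)=0$. These equations are \eqref{eq} with $\xi_j=(W_aF_j)_a$ and $G=0$. So $\Q'$ is a quotient of $\Q$, and it has a finite basis $J$ by Lemma~\ref{finite}. It contains every $W_IF_j$.

In $\Q'$ we have $\partial_{x_i}J=M_iJ$ with meromorphic matrices $M_i$. This system is integrable, since derivatives now commute. By \eqref{approx}, the value $J[\psi]$ of $J$ on $(\psi_1,\psi_2)$ satisfies it with tame error. Let $J^0$ be the exact solution that agrees with $J[\psi]$ at the center of the ball. When the radius is at most $1/\max\|M_i\|$, Gronwall's inequality shows that $J^0-J[\psi]$ is tame.

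Substituting $J^0$ for $J$ assigns an analytic function to each element of $\Q'$, away from poles, compatibly with differentiation. Let $\xi_{j,I}$ be the function assigned to $W_IF_j$. It is annihilated by the $j$-vertical fields, so it is a function of $y$. The $\xi_{j,I}$ obey every linear relation that holds among the $W_I$. They also satisfy $W_I\xi_{j,I'}-W_{I'}\xi_{j,I}=\xi_{j,[I,I']}$. They thus define a one-form in $dy'$ that is closed in $y'$.

Let $F_j$ now denote an analytic primitive of this form. Then $F_j/\lambda$ and $W_a(F_j-\psi_j)$ are tame. The sum $F_1\circ\varphi_1+F_2\circ\varphi_2$ is annihilated by all $V_b$, so it equals $-F_3\circ\varphi_3$ for some analytic $F_3$.

\emph{Demodulation.} Taking brackets shows that $W_IF_j-\omega_{j,I}$ is tame for every $I$. By \eqref{flat}, the function $b_j=e^{-iF_j}f_j$ therefore satisfies $\partial_{y'}b_j\la1$. Shrink to a ball on which the variation of $b_j$ in $y'$ is much less than the normalized integral. We may then replace $b_j(y',y'')$ by $a_j(y'')=b_j(y_0',y'')$ for a fixed $y_0'$. This gives the conclusion.
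\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
If the theorem fails for some $\eps$, there is a sequence of counterexamples with $\lambda\to\infty$ and $|\T|\ga1$. After multiplication by fixed cutoffs, $f_1,f_2$ are $\lambda$-smooth by Bernstein's inequality. So $\mathcal S(\lambda)$ holds with $\omega_j=0$. Proposition~\ref{final} gives a contradiction, once $\psi,a_1,a_2$ are normalized.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{directional}]
If the theorem fails, there is a sequence with $\|f_j\|_\infty\le1$ and $|\T|\ga1$. By symmetry, suppose that $f_1$ is the function with $|\xi'|\ge\lambda/4$. Then $f_1=\lambda^{-1}\dv_{y'}g$ with $g$ bounded.

Write $\T(f_1,f_2,f)=\langle f,F\rangle$. Then $F$ is bounded and $\T(f_1,f_2,F)=\|F\|_2^2\ga1$. Apply Proposition~\ref{final} with $f_3=F$. By hypothesis, the factor $e^{-iF_3\circ\varphi_3}=e^{iF_1\circ\varphi_1}e^{iF_2\circ\varphi_2}$ can be absorbed into $a_1a_2$. Recall that $\varphi_1'',\varphi_2''$ are functions of $\varphi_3$. Integrating $\psi$ over the fibers of $\varphi_3$ and unfolding the definition of $F$, we find a tame $\eta_1$ such that
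\[
\Big|\int\eta_1\,\big((\bar a_1f_1)\circ\varphi_1\big)\big((\bar a_2f_2)\circ\varphi_2\big)\Big|\ga1 .
\]
But $a_1$ depends only on $y''$, so $\bar a_1f_1=\lambda^{-1}\dv_{y'}(\bar a_1g)$. This contradicts Lemma~\ref{bilinear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1). No pair has a common factor, so Theorem~\ref{directional} applies with $n_j=d_j$, for any ordering of the indices. Decompose each $f_j$ into Littlewood--Paley pieces. If the largest of the three frequencies is $2^k$, the resulting form has norm $O(2^{-\delta k})$ on $(L^\infty)^3$. By H\"older's inequality, it has norm $O(1)$ on $(L^3)^3$. Interpolation gives $O(2^{-\delta'k})$ on $(L^p)^3$, for some $\delta'>0$. Summing over the pieces gives (2), provided that $3|\sigma|<\delta'$.
\end{proof}

\section{Two consequences}\label{sec:cons}

For translation invariant averages, the condition of Theorem~\ref{main} is explicit. The case $D=1$ is closely related to a lemma in \cite{CZ}.

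\begin{corollary}
Let $\gamma_1,\gamma_2$ be real analytic mappings from a connected open subset of $\R^k$ to $\R^D$. Statement (2) of Theorem~\ref{main} holds for the three mappings $x+\gamma_1(t)$, $x+\gamma_2(t)$, $x$ if and only if both of the following hold.
\begin{enumerate}
\item[(a)] $\zeta_1\cdot\gamma_1+\zeta_2\cdot\gamma_2$ is nonconstant for every nonzero $(\zeta_1,\zeta_2)\in\R^{2D}$.
\item[(b)] $1,e^{\zeta\cdot\gamma_1},e^{\zeta\cdot\gamma_2}$ are linearly independent for every nonzero $\zeta\in\mathbb C^D$.
\end{enumerate}
\end{corollary}

\begin{proof}
A failure of (a) or (b) yields a linear or exponential resonance.

Conversely, assume (a). The derivatives of each of $\gamma_1$, $\gamma_2$, $\gamma_1-\gamma_2$ then span $\R^D$, so no pair has a common factor. On a ball free of poles, a resonance is determined modulo constants by the value at one point of the basis $J$ of $\Q'$. Resonances modulo constants thus form a finite-dimensional space, which is invariant under the commuting operators $\partial_{x_i}$. If this space is nonzero, its complexification contains a common eigenvector, with eigenvalue $\zeta$. If $\zeta=0$, the $F_j$ are affine, contrary to (a). Otherwise $F_j=c_je^{\zeta\cdot y}+\text{const}$, contrary to (b).
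\end{proof}

Finally, Proposition~\ref{final} implies the main theorem of \cite{C2}, with its three auxiliary hypotheses removed.

\begin{corollary}
Let $\varphi_1,\dots,\varphi_4$ be real analytic functions near a closed disk in $\R^2$, with pairwise independent gradients. Suppose that every local analytic solution of $\sum_jF_j\circ\varphi_j=0$ has all $F_j$ constant. Then for $\eta$ smooth and supported in the open disk, and $2<p<\infty$, there exist $\sigma<0$ and $C$ with
\[
\Big|\int\prod_{j=1}^4(f_j\circ\varphi_j)\,\eta\Big|\le C\prod_{j=1}^4\|f_j\|_{W^{p,\sigma}} .
\]
\end{corollary}

\begin{proof}
The form is bounded on $(L^2)^4$. By interpolation and symmetry, it suffices to rule out a sequence of bounded $\lambda$-smooth functions for which the form is $\ga1$ and $f_4$ has frequency comparable to $\lambda$. Localize, and choose coordinates with $\varphi_4=x_1$. Cauchy-Schwarz produces a trilinear form in the functions $f_j\otimes\overline{f_j}$, for the submersions
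\[
\Phi_j(x_1,x_2,\tilde x_2)=(\varphi_j(x_1,x_2),\varphi_j(x_1,\tilde x_2)),\qquad j\le3 .
\]

No two of these have a common factor. Indeed, let $Z_j=\partial_1-k_j\partial_2$ annihilate $\varphi_j$, and write $[Z_i,Z_j]=b\,(Z_i-Z_j)$. A common factor of $\Phi_i,\Phi_j$ forces the span of their vertical fields to be integrable. This means that $b(x_1,x_2)=b(x_1,\tilde x_2)$. If $h(x_1)\ne0$ solves $h'=bh$, then $hZ_i$ and $hZ_j$ commute. Their flow coordinates are functions of $\varphi_j$ and of $\varphi_i$, and the sum of these coordinates is a function of $x_1$. This contradicts the hypothesis.

Replace $f_1$ by its dual function, which is $\lambda$-smooth. Apply Proposition~\ref{final}, with $\Phi_1$ in the role of the third mapping. Freeze the second variable of $f_1\otimes\overline{f_1}$ in the resulting correlation. This shows that $f_1$ may be replaced by $\chi_1e^{i\psi_1}$, where $\chi_1$ and $\psi_1/\lambda$ are tame and $\psi_1$ is real. Do the same for $f_2$ and $f_3$.

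By Lemma~\ref{stationary}, $\partial_2\sum_{j\le3}\psi_j\circ\varphi_j$ is tame after shrinking. So $\Psi=\sum_{j\le4}\psi_j\circ\varphi_j$ is tame for a suitable $\psi_4$. We now use a consequence of the hypothesis recorded in \cite[\S1.2]{C2}, and proved in \cite{C3,CZ}. There exist $C,N$ such that for all smooth $\psi_j$, pointwise,
\[
\sum_j|\psi_j'\circ\varphi_j|\le C\sum_{0<|\gamma|\le N}|\partial^\gamma\Psi| .
\]
Thus $f_1,f_2,f_3$ have derivatives $\la1$ on the ball. Since $f_4$ has frequency comparable to $\lambda$, one integration by parts shows that the form is small. This is a contradiction.
\end{proof}

\end{document}
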